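# Adiabatic limit of the Anderson model with a diffusing potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the spreading of a wave packet under a lattice Schrödinger equation,
$$i\partial_t\psi_t=(T+U+\omega(\varepsilon t))\psi_t,$$
in which the site potentials $\omega_x$ perform slow independent diffusions and the frozen Hamiltonian is Anderson localized. In every dimension $d$ the diffusion constant is of exact order $\varepsilon(\log 1/\varepsilon)^{2d+2}$. We obtain this from matching upper and lower bounds on the mean square displacement at all times.

---

We consider a particle on $\mathbb Z^d$ whose wave function obeys
$$i\partial_t\psi_t(x)=(T\psi_t)(x)+\big(U_x+\omega_x(\varepsilon t)\big)\psi_t(x),\qquad \psi_0=\delta_0, \tag{1}$$
where $T$ is the adjacency operator. The static potentials $U_x$ are bounded and i.i.d., possibly zero. The $\omega_x$ are independent stationary diffusions on $I=[-\lambda,\lambda]$, independent of $U$ and reflected at the endpoints. Their generator is $\rho^{-1}\partial\rho\,\partial$, where $\rho$ is a smooth, strictly positive probability density on $I$. Examples are the reflected Brownian motion and the reflected Ornstein–Uhlenbeck process. Our subject is the mean square displacement and the diffusion constant,
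$$M(t)=\sum_x|x|^2\,\mathbb E|\psi_t(x)|^2,\qquad D(\varepsilon)=\lim_{t\to\infty}M(t)/t,$$
in the adiabatic limit $\varepsilon\to0$, when the frozen Hamiltonian $H=T+V$, $V=U+\omega$, is localized.

Transport of a localized particle by slowly moving disorder is an old problem. The standard answer goes back to Thouless [1]: the particle moves by one localization length per correlation time, so that $D$ is proportional to $\varepsilon$. Under the name of transient localization, this relaxation time approximation is used to compute the mobility of organic semiconductors [2]. For differentiable noise, counting Landau–Zener transitions between neighboring sites gives the same scaling [3]. On the other hand, Wilkinson [4] and Borgonovi and Shepelyansky [5] argued that slow driving is governed by resonances between distant states, and they reached different predictions. A perturbative and numerical study of Ornstein–Uhlenbeck noise is in [6].

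The rigorous theory of Markov potentials starts with Pillet [7]. Kang and Schenker [8] and Schenker [9] proved that $D(\varepsilon)$ exists and is positive and finite. They also found its asymptotics for noise of small *amplitude* and fixed rate; see [10] for a Lindblad analogue. For slow deterministic driving, De Roeck, Elgart and Fraas [11] proved a local adiabatic theorem and showed that in one dimension eigenfunctions hybridize on all scales; see also [12]. To our knowledge the order of $D(\varepsilon)$ as $\varepsilon\to0$ was not known in any dimension.

With $L=\log(1/\varepsilon)$ we prove that, uniformly in $t\ge0$,
$$1+M(t)\ \asymp\ 1+L^{d+2}\sqrt{\varepsilon t}+L^{2d+2}\,\varepsilon t . \tag{2}$$
The motion therefore has three stages.

1. For $\varepsilon t\le L^{-2d-4}$ the packet is localized.
2. For $L^{-2d-4}\le\varepsilon t\le L^{-2d}$ it spreads subdiffusively.
3. Afterwards it diffuses, with $D\asymp\varepsilon L^{2d+2}$.

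In particular, the relaxation time approximation is wrong for Eq. (1) by a diverging factor.

The exponents have a heuristic explanation. Tunneling keeps up with the noise over distances of order $L$. Levels within this distance are spaced by $L^{-d}$, so a diffusing level meets a new partner after a time $\varepsilon^{-1}L^{-2d}$, and the particle then makes a step of length $L$. At earlier times a step has been made with probability $L^d\sqrt{\varepsilon t}$. The logarithmic length is the one behind Mott's formula for the ac conductivity, see [13].

The proof does not follow individual crossings in time. Section 1 expresses $M(t)$ through a corrected position operator, which nearly commutes with $H$ when $\varepsilon$ is small. Section 2 contains the localization assumption, a lower bound on tunneling amplitudes and the result on $D$. In Section 3, the core of the paper, we find how strongly a position operator must depend on the potential if it nearly commutes with $H$. Section 4 proves (2).

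We write $(u,v)$ and $|u|$ for the scalar product and norm of $\ell^2(\mathbb Z^d)$. For a finite matrix, $|\cdot|$ is the Hilbert–Schmidt norm. The operator $X$ multiplies by $x_1$, the cube of radius $R$ around $x$ is $\Lambda_R(x)$, and $\partial_z=\partial/\partial\omega_z$. The restriction of $H$ to $\Lambda$ is $H_\Lambda$, and $G_\Lambda=(H_\Lambda-E)^{-1}$ is extended by zero outside $\Lambda$. We fix a deterministic bound $E_0$ on the operator norm of $H$. Constants $c,C>0$ change from line to line and depend only on $d$, $\rho$ and the law of $U_0$.

## 1. A calculus of covariant kernels

We use the augmented space of [7, 8]. A kernel $A(x,y)$ depending on $(U,\omega)$ is *covariant* if translating both arguments has the same effect as translating the potentials. Put
$$\|A\|^2=\mathbb E\sum_y|A(0,y)|^2,\qquad \|\nabla A\|^2=\mathbb E\sum_{y,z}|\partial_zA(0,y)|^2 .$$
By covariance, both are invariant under transposition. Let $\mathcal H$ be the Hilbert space of covariant kernels with $\|A\|<\infty$, with scalar product $\langle\cdot,\cdot\rangle$.

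Let $\mathcal D\subset\mathcal H$ consist of the kernels that are absolutely continuous in each $\omega_z$ and have $\|\nabla A\|<\infty$. This is the form domain of the operator $\mathcal N\ge0$ with form $\|\nabla A\|^2$, and $-\mathcal N$ generates the process $\omega$. If $\bar A$ is the average of $A$ over $\omega$ at fixed $U$, the Poincaré inequality for a product measure gives
$$\|A-\bar A\|\le C\|\nabla A\|. \tag{3}$$

The map $\mathcal LA=[H,A]$ is bounded and self-adjoint on $\mathcal H$. Although $X$ is not covariant, the velocity $J=i\mathcal LX=i[T,X]$ belongs to $\mathcal H$. Hence $\mathcal LY\in\mathcal H$ for every $Y=X+F$ with $F\in\mathcal H$.

For $t>0$ set
$$F_t=(t^{-1}+\varepsilon\mathcal N-i\mathcal L)^{-1}J,\qquad q_t(A,A')=\langle A,A'\rangle+\varepsilon t\langle\nabla A,\nabla A'\rangle,\qquad S(t)=q_t(F_t,F_t).$$
With $Y_t=X+F_t$, the definition of $F_t$ reads
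$$q_t(A,F_t)=t\langle A,i\mathcal LY_t\rangle,\qquad A\in\mathcal D. \tag{4}$$

**Lemma 1 (Green–Kubo formula).** *The function $\sigma(t)=(M(t)/d)^{1/2}$ is subadditive, $\sigma(t)\le t\|J\|$, and*
$$\sigma(t)^2\le5S(t),\qquad\int_0^\infty\sigma(ut)^2e^{-u}\,du=2S(t).$$

**Proof:** Let $\mathcal U(t)$ be the propagator of Eq. (1) and $J(t)=\mathcal U(t)^*J\,\mathcal U(t)$. This is a covariant kernel that depends on the path of $\omega$. By lattice symmetry and $X\delta_0=0$,
$$\sigma(t)=\|\mathcal U(t)^*X\mathcal U(t)-X\|=\Big\|\int_0^tJ(s)\,ds\Big\|.$$
The scalar product is a trace per unit volume, so it is invariant under conjugation by covariant unitaries. Stationarity of $\omega$ then gives $\langle J(s),J(s+u)\rangle=\langle J,J(u)\rangle$. This proves the first two claims.

By Bochner's theorem $\langle J,J(u)\rangle=\int e^{iu\nu}m(d\nu)$ with a positive measure $m$, and so
$$\sigma(t)^2=\int\frac{2-2\cos t\nu}{\nu^2}\,m(d\nu).$$
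Averaging the Dyson series of $J(u)$ with the Markov property gives Pillet's formula $\langle J,J(u)\rangle=\langle J,e^{u(i\mathcal L-\varepsilon\mathcal N)}J\rangle$. Together with (4) for $A=F_t$ this yields
$$S(t)=t\,\mathrm{Re}\langle F_t,J\rangle=\int\frac{t^2}{1+t^2\nu^2}\,m(d\nu). \tag{5}$$
The remaining two claims hold for the integrands at each $\nu$. $\square$

Let $F^{\rm off}$ be the off-diagonal part of $F$, and let $\|\cdot\|_*$ be the norm dual to $\|A\|+\|\nabla A\|$.

**Lemma 2 (A priori estimates).** *Let $F\in\mathcal D$, $Y=X+F$ and $\kappa=\|\mathcal LY\|_*$. Then*

*(a)* $\|F^{\rm off}\|+\|\nabla\mathcal LY\|\le C(\kappa+\|\nabla F\|)$,

*(b)* $\|\mathcal LY\|^2\le C\kappa(\kappa+\|\nabla F\|)$,

*(c)* $\mathbb E|Y(x,x)-Y(0,0)|^2\le C|x|^2(\|\mathcal LY\|+\|\nabla F\|)^2$.

**Proof:** (a) Put $A(x,y)=(\omega_x-\omega_y)\bar F(x,y)$. Both $\|A\|$ and $\|\nabla A\|$ are fixed positive multiples of $\|\bar F^{\rm off}\|$. We have
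$$\mathcal LY=[T+U,X+\bar F]+A+\mathcal L(F-\bar F).$$
The first term does not depend on $\omega$, so it is orthogonal to $A$. Taking the scalar product with $A$ and using (3) gives $\|\bar F^{\rm off}\|\le C(\kappa+\|\nabla F\|)$. By (3) the same holds for $F^{\rm off}$.

If $P_z$ projects on $\delta_z$, then $\partial_z\mathcal LY=[H,\partial_zF]+[P_z,F]$. Hence $\|\nabla\mathcal LY\|\le C(\|\nabla F\|+\|F^{\rm off}\|)$.

(b) Combine (a) with $\|\mathcal LY\|^2\le\kappa(\|\mathcal LY\|+\|\nabla\mathcal LY\|)$.

(c) For neighbors $x,x'$, the entry $(\mathcal LY)(x,x')$ equals $Y(x',x')-Y(x,x)$ plus boundedly many off-diagonal entries of $F$ with bounded coefficients. Apply (a) and sum along a path. $\square$

## 2. Assumption and first results

We assume localization at all energies, in the fractional moment form.

**Assumption 1.** *There is $s\in(0,1)$ such that for all finite $\Lambda\subset\mathbb Z^d$, all $x,y\in\Lambda$ and all real $E$,*
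$$\mathbb E|G_\Lambda(x,y)|^s\le Ce^{-c|x-y|}. \tag{6}$$

For $d=1$ this always holds [14, Theorem 4.1]. For $d\ge2$ it holds at strong disorder, meaning that the density of $U_0+\omega_0$ is uniformly small [15, 16]. This covers strong purely dynamic disorder. It also covers noise of any fixed amplitude on top of strong static disorder.

We use the following standard facts, see [16]. Under (6) the spectrum of $H$ is almost surely pure point and simple (for simplicity see [17]). The eigenfunction correlator $Q_\Lambda(x,y)=\sum_E|(\delta_x,1_{\{E\}}(H_\Lambda)\delta_y)|\le1$ satisfies
$$\mathbb E\,Q_\Lambda(x,y)\le Ce^{-c|x-y|} \tag{7}$$
for finite $\Lambda$ and for $\Lambda=\mathbb Z^d$, where we call it $Q$. Since $\rho$ is bounded, we also have the Wegner estimate and spectral averaging,
$$\mathbb P\big(\operatorname{dist}(E,\operatorname{spec}H_\Lambda)\le\eta\big)\le C|\Lambda|\eta,\qquad\int\mathrm{Im}\,(\delta_0,(H-E-i\eta)^{-1}\delta_0)\,\rho(\omega_0)\,d\omega_0\le C. \tag{8}$$

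We also recall how to tune a site into resonance with a given energy $E$. For $a$ in a finite set $\Lambda$ define
$$\varphi_a^\Lambda=\delta_a-G_{\Lambda\setminus a}T\delta_a,\qquad v_a^\Lambda=E-(T\varphi_a^\Lambda)(a).$$
Neither depends on $V_a$, and
$$\varphi_a^\Lambda(a)=1,\qquad(H_\Lambda-E)\varphi_a^\Lambda=(V_a-v_a^\Lambda)\delta_a. \tag{9}$$
Moreover $dv_a^\Lambda/dE=|\varphi_a^\Lambda|^2$. Let $\mu^v$ be the spectral measure of $\delta_a$ for $H_\Lambda$ with $V_a=v$. Its atoms are the solutions of $v_a^\Lambda(E)=v$, with masses $|\varphi_a^\Lambda|^{-2}$. A change of variables therefore gives, for $f\ge0$,
$$\int f(E,v_a^\Lambda(E))\,dE=\iint f(E,v)\,\mu^v(dE)\,dv. \tag{10}$$
In particular $E\mapsto v_a^\Lambda(E)$ preserves Lebesgue measure, which is Boole's identity.

Localization bounds tunneling amplitudes from above. We need a bound from below as well.

**Proposition 3 (Tunneling amplitude).** *Let $a,b$ be sites of a cube $\Lambda$ at lattice distance $n\ge2$. Put $\Lambda'=\Lambda\setminus\{a,b\}$ and $\tau=(T\delta_a,G_{\Lambda'}T\delta_b)$. Then $\mathbb E|\tau|^{-1/4}\le C^n$ for $|E|\le E_0$.*

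**Proof:** Suppose that $p$ is affine in each $V_x$, $x\in W$, and that $\prod_{x\in W}V_x$ has coefficient $\pm1$ in $p$. Integrating one variable at a time gives
$$\mathbb E|p|^{-1/2}\le C^{|W|}. \tag{11}$$

Write $\Delta(W)=\det(H_W-E)$. Take a shortest path from $a$ to $b$ and let $P$ be its set of interior sites. Let $W_0\subset\Lambda'\setminus P$ be the set of sites adjacent to the path. Put $Z=P\cup W_0$ and $O=\Lambda'\setminus Z$.

The product $\tau\Delta(\Lambda')$ is, up to sign, the determinant of $H_{\Lambda'}-E$ bordered by $T\delta_a$ and $T\delta_b$. Its coefficient of $\prod_{x\in W_0}V_x$ is obtained by deleting the sites of $W_0$. This disconnects $P$ from $O$, and the end-to-end Green function of $P$ is $\pm1/\Delta(P)$. So the coefficient is $\pm\Delta(O)$, and (11) applies to
$$p=\tau\,\Delta(\Lambda')/\Delta(O).$$

It remains to bound the ratio of determinants. Let $A$ be the set of sites of $O$ adjacent to $Z$, and let $g$ be the real symmetric matrix $G_O$ restricted to $A$. By Schur complements,
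$$\frac{\Delta(\Lambda')}{\Delta(O)}=\det(H_Z-E-T_{ZA}\,g\,T_{AZ})=\det(1+ig)\,\det\begin{pmatrix}H_Z-E&T_{ZA}\,g(1+ig)^{-1}\\T_{AZ}&(1+ig)^{-1}\end{pmatrix}.$$
The last matrix has operator norm at most $C$ and size at most $Cn$, so its determinant has modulus at most $C^n$. By Jacobi's formula for principal minors,
$$\det(1+ig)=\sum_{W\subset A}i^{|W|}\,\Delta(O\setminus W)/\Delta(O).$$
Applying (11) to each $\Delta(O)/\Delta(O\setminus W)$ gives $\mathbb E|\det(1+ig)|^{1/2}\le(1+C)^{|A|}$. Thus $\mathbb E|\Delta(\Lambda')/\Delta(O)|^{1/2}\le C^n$. The Cauchy–Schwarz inequality finishes the proof. $\square$

Our result on the diffusion constant is the following.

**Theorem 4.** *Under Assumption 1, for all sufficiently small $\varepsilon>0$,*
$$c\,\varepsilon\,(\log1/\varepsilon)^{2d+2}\le D(\varepsilon)\le C\,\varepsilon\,(\log1/\varepsilon)^{2d+2}.$$

It follows by letting $t\to\infty$ in Theorem 7 below. Only the existence of the limit is taken from [8, 9].

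## 3. Almost conserved position operators

Time plays no role in this section. The first proposition constructs a position operator that nearly commutes with $H$, by giving one common position to each cluster of nearly resonant states. The second shows that the construction is optimal.

**Proposition 5.** *There is $c_0>0$ such that for every large integer $R$ and every $\eta\in[R^{-d-2},c_0R^{-d}]$ there is a real symmetric $F\in\mathcal D$ with*
$$\|\mathcal L(X+F)\|\le Ce^{-cR},\qquad\|F\|^2+\eta^2\|\nabla F\|^2\le CR^{d+2}\eta .$$

**Proof:** It is enough to find a real $F$, because symmetrization does not increase any of the three norms.

*Step 1: energy windows.* Choose smooth functions $k,\tilde k$ with values in $[0,1]$, supported in $[-1,1]$ and $[-2,2]$ respectively, with $\sum_{j\in\mathbb Z}k(\cdot-j)=1$ and $k\tilde k=k$. Put
$$k_j=k(H/\eta-j),\qquad\tilde k_j=\tilde k(H/\eta-j),\qquad G_j=(H/\eta-j-i)^{-1}.$$
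All sums run over $|j|\le E_0/\eta+1$. We claim that for random vectors $v_j$,
$$\Big|\sum_jk_jv_j\Big|^2+\eta^2\sum_z\Big|\partial_z\sum_jk_jv_j\Big|^2\le C\sum_j\Big(|G_jv_j|^2+\eta^2\sum_z|G_j\partial_zv_j|^2\Big), \tag{12}$$
and likewise with $\tilde k_j$ in place of $k_j$.

Write $k_j=G_jf_jG_j$, where $f_j=f(H/\eta-j)$ and $f(u)=(u-i)^2k(u)$. Duhamel's formula,
$$\eta\,\partial_ze^{isH/\eta}=i\int_0^se^{i(s-s')H/\eta}P_z\,e^{is'H/\eta}\,ds',$$
and $\sum_z|P_zv|^2=|v|^2$ give $\sum_z|\eta(\partial_ze^{isH/\eta})v|^2\le s^2|v|^2$. By Fourier transformation $\sum_z|\eta(\partial_zf_j)v|^2\le C|v|^2$. Since $\eta\,\partial_zG_j=-G_jP_zG_j$, we get
$$\eta\,\partial_zk_j=G_jB_{jz}G_j\qquad\text{with}\qquad\sum_z|B_{jz}v|^2\le C|v|^2.$$
Finally $\sum_jG_jG_j^*\le C$, so $|\sum_jG_jw_j|^2\le C\sum_j|w_j|^2$ for any vectors $w_j$. This proves (12).

*Step 2: resonant clusters.* Fix $j$. Regard $H-j\eta$ as a map from $\ell^2(\Lambda_R(x))$ to $\ell^2(\mathbb Z^d)$, and let $\alpha_x\le\beta_x$ be its two smallest singular values. Define two infima over nearest neighbor paths $\pi$ starting at $x$:
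$$m_n(x)=\inf_{\pi\text{ ends in }\{y_1\le n\}}\ \max_{y\in\pi}\alpha_y,\qquad m(x)=\inf_\pi\ \max\Big(\beta_{\mathrm{end}(\pi)},\ \max_{y\in\pi}\alpha_y\Big).$$
A path may consist of $x$ alone. Let $\chi$ equal $1$ on $[0,3\eta]$, equal $0$ on $[4\eta,\infty)$, and be affine in between. Put
$$g_j(x)=x_1-\sum_{n<x_1}\chi(m_n(x)),\qquad\theta_j(x)=\chi(m(x)).$$
Thus $g_j(x)$ is a smoothed left end of the resonant cluster of $x$, and $\theta_j(x)$ detects a double resonance in that cluster. They have two properties.

(i) If $x,x'$ are neighbors with $\alpha_x,\alpha_{x'}\le3\eta$, then $g_j(x)=g_j(x')$ and $\theta_j(x)=\theta_j(x')$.

(ii) If $\beta_x\le3\eta$, then $\theta_j(x)=1$.

Property (ii) is immediate. For (i), a path from one of the two sites extends to a path from the other, so $\chi(m)$ and all $\chi(m_n)$ agree at $x$ and $x'$. If $x_1'=x_1+1$, the sum in $g_j(x')$ has one more term, and this term equals $1$.

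Next we bound $g_j(0)$ and $\theta_j(0)$ by quantities independent of $\omega_0$. Define $\hat\alpha_y$ like $\alpha_y$, with $\Lambda_R(y)\setminus\{0\}$ in place of $\Lambda_R(y)$. It does not depend on $\omega_0$. It satisfies $\hat\alpha_y\le\beta_y$, and it equals $\alpha_y$ for $y\notin\Lambda_R(0)$.

Let $\varrho_j$ be the largest sup-norm of a site in the connected component of $0$ in $\Lambda_R(0)\cup\{y:\hat\alpha_y\le4\eta\}$. Let $\mathcal A_j$ be the event that $\hat\alpha_y\le4\eta$ for some $y\in\Lambda_{R+1}(0)$. At most $\varrho_j$ terms in $g_j(0)$ are nonzero. If $\theta_j(0)\ne0$ then $\mathcal A_j$ occurs: consider the first site of the relevant path outside $\Lambda_R(0)$, or its endpoint if there is no such site.

The functions $m_n(0)$ and $m(0)$ are $1$-Lipschitz in $\omega$ for the sup-norm, so their gradients have $\ell^2$ norm at most $1$. A gradient vanishes almost everywhere on the zero set of its function. Therefore
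$$|\theta_j(0)g_j(0)|+\eta\,|\nabla(\theta_j(0)g_j(0))|\le3\varrho_j1_{\mathcal A_j},\qquad\eta\,|\nabla\theta_j(0)|\le1. \tag{13}$$

Tile $\mathbb Z^d$ by cubes of side $R$, and call a tile open if it contains a site with $\hat\alpha_y\le4\eta$. In that case $H$, restricted to the $R$-neighborhood of the tile with $0$ removed, has an eigenvalue within $4\eta$ of $j\eta$. By (8) a tile is open with probability at most $p=CR^d\eta$. In the same way $\mathbb P(\mathcal A_j)\le p$.

If $\varrho_j\ge nR$, there is a self-avoiding path of $n$ tiles from the origin, all but $3^d$ of which are open. Among these, at least $cn-C$ have disjoint $R$-neighborhoods and are independent. Hence $\mathbb P(\varrho_j\ge nR)\le(2d)^np^{cn-C}$. For small $c_0$ this is at most $2^{-n}p$ once $n$ exceeds a constant. Consequently
$$\mathbb E[\varrho_j^q1_{\mathcal A_j}]\le CR^{q+d}\eta,\qquad q=2,4. \tag{14}$$

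*Step 3: the operator and its size.* Regard $g_j$ and $\theta_j$ as multiplication operators and set
$$Y=\sum_j\Big(\theta_jg_jk_j+(1-\theta_j)k_jX\tilde k_j\Big),\qquad F=Y-X.$$
A translation adds the same constant to $X$ and to all $g_j$, and hence to $Y$. So $F$ is covariant. Its row at the origin is the vector
$$\sum_jk_j\,\theta_j(0)g_j(0)\delta_0+\sum_j\tilde k_j\,(1-\theta_j(0))Xk_j\delta_0 .$$
We apply (12) to the two sums separately.

By (13), the first contributes at most $C\sum_j\mathbb E[\varrho_j^21_{\mathcal A_j}|G_j\delta_0|^2]$ to $\|F\|^2+\eta^2\|\nabla F\|^2$. The average of $|G_j\delta_0|^2$ over $\omega_0$ is at most $C\eta$ by (8). There are at most $C/\eta$ values of $j$, so (14) bounds this contribution by $CR^{d+2}\eta$.

For the second sum, expansion in eigenfunctions gives
$$\sum_j|k_j(y,0)|\le Q(y,0),\qquad\eta\sum_j|\partial_zk_j(y,0)|\le C\,Q(y,z)Q(z,0).$$
The second inequality uses that the absolute divided differences of the functions $k(\cdot-j)$ have a bounded sum. The contribution is thus at most
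$$C\,\mathbb E\sum_y|y|^2\Big(Q(y,0)^2+\sum_zQ(y,z)^2Q(z,0)^2\Big)\le C\le CR^{d+2}\eta .$$

*Step 4: the commutator.* Since $k_j$ and $\tilde k_j$ commute with $H$,
$$\mathcal LY=\sum_j\Big([T,\theta_jg_j]k_j-[T,\theta_j]k_jX\tilde k_j+(1-\theta_j)k_j[T,X]\tilde k_j\Big). \tag{15}$$
We estimate the row at the origin for a single $j$, which suffices because the number of terms is polynomial in $R$. Call a random variable *small* if its $L^4$ norm is at most $Ce^{-cR}$.

Consider the real normalized eigenfunctions $\phi$ of $H$ with eigenvalue within $2\eta$ of $j\eta$. Let $P_{\rm in}$ project on those whose norm outside $\Lambda_{R-1}(0)$ is at most $\eta^2$, and $P_{\rm out}$ on the others. Then
$$|P_{\rm out}\delta_x|\le\sum_{\phi\ {\rm out}}|\phi(x)|\le\eta^{-2}\sum_{y\notin\Lambda_{R-1}(0)}Q(x,y),$$
so $P_{\rm out}1_{\Lambda_{R/2}(0)}$ is small in norm by (7). Truncating eigenfunctions to $\Lambda_{R-1}(0)$ shows two things. If $P_{\rm in}\ne0$, then $\alpha_x\le3\eta$ for $|x|\le1$. If $P_{\rm in}$ has rank at least two, then $\beta_0\le3\eta$.

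By (i), the first two terms of (15) have zero row at the origin unless $P_{\rm in}=0$. In that case, for $|x|=1$,
$$|k_j\delta_x|\le|P_{\rm out}\delta_x|,\qquad|Xk_j\delta_x|\le R\,|P_{\rm out}\delta_x|+\sum_{|y|>R}|y|\,Q(x,y),$$
and both bounds are small. The coefficients $\theta_jg_j$ at these sites have $L^4$ norm at most $CR$ by (14). So these rows have $L^2$ norm at most $Ce^{-cR}$.

By (ii), the third term has zero row unless $P_{\rm in}$ has rank at most one. In that case $P_{\rm in}[T,X]P_{\rm in}=0$, because $[T,X]$ is real and antisymmetric. The row has norm at most $|(P_{\rm in}+P_{\rm out})[T,X]v|$, where $v=k_j\delta_0$. The part with $P_{\rm in}$ is small because $v-P_{\rm in}v$ is small. The part with $P_{\rm out}$ is small because $v$ is small outside $\Lambda_{R/4}(0)$, by (7). $\square$

**Proposition 6.** *Let $\delta>0$ be sufficiently small and $h=\log(1/\delta)$. If $F\in\mathcal D$ and $\|\mathcal L(X+F)\|\le\delta$, then*

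*(a)* $\|\nabla F\|\ge c\,h^{d+1}$,

*(b)* $\|F\|^2+\eta^2\|\nabla F\|^2\ge c\,h^{d+2}\eta$ *for all* $\eta\in[h^{-d-3},h^{-d}]$.

**Proof:** We may assume $\|\nabla F\|\le h^{d+3}$, since otherwise both claims hold. We may replace $F$ by its real symmetric part. By density, at the price of $\|\mathcal LY\|\le2\delta$ for $Y=X+F$, we may also assume that $F$ has finite range and that each entry is a smooth function of finitely many $\omega_z$.

Let $\gamma\in(0,1)$ be a small constant, fixed in Step 2 independently of $\delta$. Put
$$\ell=\lfloor(\gamma h/4)^{1/2}\rfloor,\qquad R=\ell^2,\qquad N=R^d.$$
A quantity is *negligible* if it is $O(R^{-n})$ for every $n$. Let $B=\{0,\dots,R-1\}^d$ and $B'=B+2Re_1$. We will pick a nearly resonant site in each cube, and show that $Y$ must give both the same position once they are tuned to resonance.

*Step 1: choice of the sites.* Divide each of the two cubes into $\ell^d$ cells of side $\ell$. The core of a cell consists of its sites at distance at least $\ell/4$ from its complement. For an energy $E$ and a site $a$ in the core of a cell $\Gamma$, write
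$$\varphi_a=\varphi_a^\Gamma,\qquad v_a=v_a^\Gamma,\qquad\xi_a=V_a-v_a .$$
Let $K$ be a large constant and $\bar\eta=\ell^{-d}/K$. Call $a$ *admissible* if
$$|\varphi_a|\le K,\qquad|v_a-U_a|\le\lambda/2,\qquad\operatorname{dist}(E,\operatorname{spec}H_{\Gamma\setminus a})>2\bar\eta .$$
Admissibility does not depend on $\omega_a$, and by (9) it implies $|E|\le E_0$.

The atoms of $\mu^v$ with mass below $K^{-2}$ have total mass at most
$$K^{-1}\sum_E|1_{\{E\}}(H_\Gamma)\delta_a|\le K^{-1}\sum_yQ_\Gamma(a,y).$$
By (10) and (7), the energies satisfying the first two conditions have expected measure at least $\lambda-C/K$. The third condition removes measure at most $4/K$. We fix $K$ so that $\int\mathbb P(a\text{ admissible})\,dE\ge\lambda/2$.

It follows that there is a deterministic set $\mathcal E\subset[-E_0,E_0]$ with $|\mathcal E|\ge c$ on which the expected number of admissible sites in a cell is at least $c\ell^d$. We abbreviate
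$$\mathbf E[f]=\int_{\mathcal E}\mathbb E[f]\,dE .$$

A cell contains at most $4K^2$ admissible sites with $|\xi_a|\le\bar\eta$. Indeed, if there is one such site, then by interlacing the spectral projection $P$ of $H_\Gamma$ on $[E-2\bar\eta,E+2\bar\eta]$ has rank at most one. For each such site, (9) gives $|(1-P)\varphi_a|\le1/2$. Hence $1=\varphi_a(a)\le K|P\delta_a|+1/2$, while $\sum_a|P\delta_a|^2\le1$.

Let $E\in\mathcal E$ and $\eta\le\bar\eta$. Given that $a$ is admissible, $|\xi_a|\le\eta$ has probability at least $c\eta$. By the count above, a cell contains such a site with probability at least $c\ell^d\eta$. Let $r$ be the minimum of $|\xi_a|$ over the admissible $a\in B$, with $r=\infty$ if there are none. The cells are independent, so
$$\mathbb P(r>\eta)\le e^{-cN\eta},\qquad E\in\mathcal E,\quad\eta\le\bar\eta . \tag{16}$$

We *select* the minimizing site $a$, breaking ties lexicographically, and put $y=(Y\varphi_a)(a)$. If $r=\infty$ we put $y=Y(0,0)$. The translated construction in $B'$ gives $r'$, a selected site $b$, and $y'$. Since $F$ is covariant and $\varphi_a(a)=1$,
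$$\mathbb E[y'-y]=2R . \tag{17}$$
Put $r_*=\max(r,r')$.

*Step 2: a good event.* Let $\Lambda=\Lambda_{R^2}(0)$. For core sites $a\in B$ and $b\in B'$, let $\Lambda'$ and $\tau$ be as in Proposition 3, and put
$$u_a=\varphi_a^{\Lambda\setminus b},\qquad v_a^*=v_a^{\Lambda\setminus b},\qquad w_a=1_{\Lambda^c}Tu_a.$$
Define $u_b,v_b^*,w_b$ symmetrically. None of these depends on $\omega_a$ or $\omega_b$. We claim that for small $\gamma$, outside an event of negligible probability, every pair satisfies
$$|\tau|\ge e^{-R/\gamma},\qquad|w_x|\le e^{-\gamma R^2},\qquad|u_x-\varphi_x|\le e^{-\gamma\ell}\qquad(x=a,b). \tag{18}$$

There are at most $N^2$ pairs, so it suffices to consider one. The first two bounds follow by Markov's inequality from Proposition 3 and from (6) on $\Lambda'$. For the third, use
$$u_a-\varphi_a=-G_{\Lambda'}1_{\Gamma^c}T\varphi_a.$$
Up to negligible probability, $G_{\Lambda'}$ has operator norm at most $e^{\gamma\ell}$ by (8), and $|1_{\Gamma^c}T\varphi_a|\le e^{-2\gamma\ell}$ by (6) on $\Gamma\setminus a$. This proves the claim. Note that (18) implies $|v_x^*-v_x|\le2d\,e^{-\gamma\ell}$.

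Let $\mathcal G$ be the event that $r_*\le\bar\eta$ and (18) holds for all pairs. By (16), its complement has negligible probability, uniformly in $E\in\mathcal E$.

Let $\hat Y$ and $Z$ be the restrictions of $Y-Y(0,0)\mathbb 1$ and of $\mathcal LY$ to $\Lambda_{R^2+1}(0)$. Lemma 2 gives, for every $z$,
$$\mathbb E\big[|\hat Y|^2+|\partial_z\hat Y|^2+|\partial_zZ|^2\big]\le R^C,\qquad\mathbb E|Z|^2\le R^C\delta^2 . \tag{19}$$
Since $|y'-y|\le2K|\hat Y|$, the quantity $\mathbf E[1_{\mathcal G^c}|y'-y|]$ is negligible.

*Step 3: at resonance the positions agree.* Fix a pair $a,b$. Let $\mathcal G_{ab}$ be the event that both sites are admissible and (18) holds for this pair. It does not depend on $\omega_a,\omega_b$. Put
$$\Phi_{ab}=(Y\varphi_b)(b)-(Y\varphi_a)(a)=(\hat Y\varphi_b)(b)-(\hat Y\varphi_a)(a).$$
For the selected pair this is $y'-y$.

Let $\omega^0$ be obtained from $\omega$ by setting $(V_a,V_b)=(v_a,v_b)$, and $\omega^*$ by setting $(V_a,V_b)=(v_a^*,v_b^*)$. On $\mathcal G_{ab}$ the new values of $\omega_a,\omega_b$ lie in $I$. The vectors $\varphi_a,\varphi_b$ are unaffected. We claim that
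$$\mathbf E\big[1_{\mathcal G_{ab}}|\Phi_{ab}(\omega^0)|^2\big]\ \text{ is negligible.} \tag{20}$$

Go from $\omega^0$ to $\omega^*$ by changing first $\omega_a$ and then $\omega_b$. The square of the first change of $\hat Y$ is at most $Ce^{-\gamma\ell}\int_I|\partial_a\hat Y|^2d\omega_a$, evaluated at $V_b=v_b(E)$. By (10), the integral over $E$ is bounded by an integral over $\omega_b\in I$. The result is negligible by (19). The second change takes place at $V_a=v_a^*(E)$ and is treated in the same way. So it suffices to prove (20) with $\omega^*$ in place of $\omega^0$.

At $\omega^*$ we have
$$(H-E)u_a=-\tau\delta_b+w_a,\qquad(H-E)u_b=-\tau\delta_a+w_b.$$
Because $Y$ is symmetric, this gives the exact identity
$$(u_a,Zu_b)=-\tau\big[(\hat Yu_b)(b)-(\hat Yu_a)(a)\big]+(w_a,\hat Yu_b)-(u_a,\hat Yw_b).$$
Thus on $\mathcal G_{ab}$,
$$|\Phi_{ab}(\omega^*)|\le Ce^{R/\gamma}|Z(\omega^*)|+C\big(e^{-\gamma\ell}+e^{R/\gamma-\gamma R^2}\big)|\hat Y(\omega^*)| .$$
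For $f=\hat Y$ or $f=Z$, use the inequality $\sup_{\omega_a}|f|^2\le C\int_I(|f|^2+|f||\partial_af|)\,d\omega_a$ and then (10) for $v_b^*$. We obtain
$$\mathbf E\big[1_{\mathcal G_{ab}}|f(\omega^*)|^2\big]\le C\,\mathbb E\big[|f|^2+|f||\partial_af|\big].$$
By (19) this is at most $R^C$ for $\hat Y$ and at most $R^C\delta$ for $Z$. Since $\delta\le e^{-4R/\gamma}$, (20) follows.

*Step 4: the cost of tuning.* Let $\eta\le\bar\eta$, and let $A\subset\{r_*\le\eta\}$ be an event, which may depend on $E$. We claim that
$$\mathbf E\big[1_A|y'-y|\big]\le C\eta\,\big(N\eta\,\mathbf E[1_A]\big)^{1/2}\|\nabla F\|+\text{negligible}. \tag{21}$$

Let $a,b$ be the selected sites. By Step 2, and by (20) summed over all pairs, we may replace $y'-y$ with $\Phi_{ab}(\omega)-\Phi_{ab}(\omega^0)$. For $0<\theta<1$ let $\omega^\theta$ be obtained by changing $\omega_a,\omega_b$ so that $(\xi_a,\xi_b)$ becomes $(\theta\xi_a,\theta\xi_b)$. Put $\zeta_x^2=\sum_{x',z}|\partial_zF(x,x')|^2$, so that $\mathbb E\zeta_x^2=\|\nabla F\|^2$. On $A$,
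$$|\Phi_{ab}(\omega)-\Phi_{ab}(\omega^0)|\le2K\eta\int_0^1(\zeta_a+\zeta_b)(\omega^\theta)\,d\theta . \tag{22}$$

For a fixed pair, consider the event that this pair is selected and $r_*\le\eta$. Let $\Omega_{ab}^\theta$ be its image under $\omega\mapsto\omega^\theta$. The map has Jacobian $\theta^2$, and $\rho$ is bounded above and below. Hence
$$\mathbf E\big[1_{\{r_*\le\eta\}}\zeta_a(\omega^\theta)^2\big]\le C\theta^{-2}\sum_{a,b}\mathbf E\big[1_{\Omega_{ab}^\theta}\,\zeta_a^2\big].$$

On $\Omega_{ab}^\theta$ both sites are admissible and $|\xi_a|,|\xi_b|\le\theta\eta$. In addition, $|\xi_b|\le\theta|\xi_{b'}|$ for every admissible $b'$ in any other cell of $B'$, because the map leaves those cells unchanged. So, almost surely, all the sites $b$ for which a given configuration belongs to $\Omega_{ab}^\theta$ lie in one cell. By the count in Step 1,
$$\sum_b1_{\Omega_{ab}^\theta}\le4K^2\,1_{\{|\xi_a|\le\theta\eta\}} .$$
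By (10) the last indicator has integral $2\theta\eta$ over $E\in\mathbb R$, and $\zeta_a$ does not depend on $E$. Therefore
$$\mathbf E\big[1_{\{r_*\le\eta\}}\zeta_a(\omega^\theta)^2\big]\le C\theta^{-1}N\eta\,\|\nabla F\|^2 .$$
The same holds for $\zeta_b$. Applying the Cauchy–Schwarz inequality in (22) at each $\theta$ proves (21), since $\theta^{-1/2}$ is integrable.

*Step 5: conclusion.* For (a), put $\eta_j=\min(2^j/N,\bar\eta)$ for $j\ge0$. Split $\{r_*\le\bar\eta\}$ into $A_0=\{r_*\le\eta_0\}$ and the $O(\log N)$ events $A_j=\{\eta_{j-1}<r_*\le\eta_j\}$. By (16), $\mathbf E[1_{A_j}]\le Ce^{-c2^j}$. The event $\{r_*>\bar\eta\}$ is contained in $\mathcal G^c$. So (17) and (21) give
$$2R\,|\mathcal E|\le\frac CN\|\nabla F\|\sum_{j\ge0}2^{3j/2}e^{-c2^j}+\text{negligible}.$$
Thus $\|\nabla F\|\ge cRN\ge ch^{d+1}$.

For (b), take $A=\{r_*\le\eta\}$. Here $N\eta\le1$ and the two cubes are independent, so (16) gives $\mathbf E[1_A]\ge c(N\eta)^2$. Since $b_1-a_1\ge R$, on $A$ we have
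$$R\le|y'-y|+K|F(a,\cdot)|+K|F(b,\cdot)| .$$
Summing over the possible $a$ and using (10) gives $\mathbf E[1_A|F(a,\cdot)|^2]\le2N\eta\|F\|^2$, and likewise for $b$. Together with (21),
$$R\,\mathbf E[1_A]\le C\big(N\eta\,\mathbf E[1_A]\big)^{1/2}\big(\|F\|+\eta\|\nabla F\|\big)+\text{negligible}.$$
The left side is at least $R^{-C}$, so it absorbs the last term. We conclude that $\|F\|+\eta\|\nabla F\|\ge cR(N\eta)^{1/2}$, which is (b). $\square$

## 4. Full time dependence and its proof

We now combine the two propositions with the formula of Section 1. Bounding a Green–Kubo formula by a trial corrector is a standard device [18], which was used for a localized harmonic chain with noise in [19].

**Theorem 7.** *Suppose that Assumption 1 holds. Let $L=\log(1/\varepsilon)$ and*
$$\Psi(t)=L^{d+2}\sqrt{\varepsilon t}+L^{2d+2}\,\varepsilon t .$$
*There are $\varepsilon_0,c,C>0$ such that for all $0<\varepsilon\le\varepsilon_0$ and all $t\ge0$,*
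$$c\,(1+\Psi(t))\le1+M(t)\le C\,(1+\Psi(t)).$$

**Proof:** The definition of $S$ and Eq. (4) give
$$\|\nabla F_t\|^2\le\frac{S(t)}{\varepsilon t},\qquad\|\mathcal LY_t\|_*^2\le\frac{\max(1,\varepsilon t)}{t^2}\,S(t). \tag{23}$$

*Upper bound.* For $t\le1$ it follows from $\sigma(t)\le t\|J\|$, so let $t\ge1$. Then (23) and Lemma 2(a) give $\|F_t^{\rm off}\|^2\le CS(t)/(\varepsilon t)$.

Let $F\in\mathcal D$ be real and symmetric, and $Y=X+F$. Insert $J=i\mathcal LY-i\mathcal LF$ into (5), move $\mathcal L$ onto $F_t$ in the second term, and use (4). The result is
$$S(t)=\mathrm{Re}\Big(t\langle F_t,i\mathcal LY\rangle+q_t(F_t,F)-t\langle J,F\rangle\Big).$$
The last term drops out, because $J$ is imaginary and $F$ is real. The kernel $\mathcal LY$ is antisymmetric, so only $F_t^{\rm off}$ enters the first term. By the Cauchy–Schwarz inequality,
$$S(t)\le C\Big(\frac t\varepsilon\|\mathcal LY\|^2+\|F\|^2+\varepsilon t\|\nabla F\|^2\Big).$$

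Take $F$ from Proposition 5, with $R=\lceil C_1L\rceil$ and $C_1$ so large that $\|\mathcal LY\|\le\varepsilon$. Then
$$S(t)\le C\varepsilon t+CR^{d+2}\Big(\eta+\frac{\varepsilon t}\eta\Big).$$
Choose for $\eta$ the point of $[R^{-d-2},c_0R^{-d}]$ nearest to $\sqrt{\varepsilon t}$. This yields
$$S(t)\le C(1+\Psi(t)), \tag{24}$$
and Lemma 1 gives the upper bound on $M(t)$.

*Lower bound.* If $\varepsilon t<L^{-2d-4}$, then $\Psi(t)\le2$ and there is nothing to prove. So let $\varepsilon t\ge L^{-2d-4}$. Then $t\ge1$ for small $\varepsilon$, $\Psi(t)\ge1$, and (24) gives $S(t)\le C\varepsilon tL^{2d+4}$. By (23),
$$\|\nabla F_t\|\le CL^{d+2},\qquad\|\mathcal LY_t\|_*\le C\varepsilon L^{2d+4}.$$
Lemma 2(b) now shows that $\|\mathcal LY_t\|\le\varepsilon^{1/3}$ for small $\varepsilon$.

Apply Proposition 6 to $F_t$ with $h=L/3$. If $\varepsilon t\ge L^{-2d}$ use part (a). Otherwise use part (b) with $\eta=\sqrt{\varepsilon t}$. In both cases
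$$S(t)=\|F_t\|^2+\varepsilon t\|\nabla F_t\|^2\ge c\,\Psi(t). \tag{25}$$

By Lemma 1 this is a lower bound on a time average of $\sigma^2$, and it remains to remove the average. For $n\ge1$ and $u\ge0$, subadditivity gives $\sigma(unt)\le un\,\sigma(t)+\sup_{s\le t}\sigma(s)$. We have $\Psi(nt)\ge\sqrt n\,\Psi(t)$. Using (25) at time $nt$, Lemma 1 and the upper bound, we find
$$c\sqrt n\,\Psi(t)\le2S(nt)\le4n^2\sigma(t)^2+C\,\Psi(t),$$
with $c,C$ independent of $n$. Fixing $n$ large enough gives $\sigma(t)^2\ge c\,\Psi(t)$. $\square$

We close with the limits of the result. We have not shown that $D(\varepsilon)/(\varepsilon L^{2d+2})$ converges. The proof uses bounded potentials and localization at all energies. Finally, the exponent $2d+2$ reflects the Brownian motion of the levels. For potentials that are differentiable in time, as in [3, 4], the heuristic count of the introduction suggests the exponent $d+2$ instead, and our theorems do not cover that case.
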